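\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\id}{\mathrm{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}

\title{On groups, tree-like scales force superdiffusive random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider simple random walk on a group $G$ that is not virtually cyclic. We prove that if the ball of radius $R$ is $\delta$-hyperbolic and $R/\delta$ is large, then at some time $n\le R\delta(R/\delta)^{o(1)}$ the expected maximal displacement is at least $(R/\delta)^{1/2-o(1)}\sqrt n$. In particular, a diffusive group that is not virtually cyclic cannot be lacunary hyperbolic. This confirms a prediction of Erschler and Zheng \cite{EZ26}. The groups they constructed show that the exponent $1/2$ is sharp.
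\end{abstract}

\section{Introduction}

Throughout, $\mu$ is a symmetric probability measure on an infinite group $G$, and its support $S$ is finite and generates $G$. Write $|g|$ for word length with respect to $S$, $d(x,y)=|x^{-1}y|$ for the word metric, and $B(R)=\{g:|g|\le R\}$. For the $\mu$-random walk $(W_n)$ started at $\id$, put
\[
L_\mu(n)=\bE|W_n|,\qquad L^*_\mu(n)=\bE\max_{0\le k\le n}|W_k|.
\]
Lee and Peres \cite{LP13} proved that $L_\mu(n)\ge c\sqrt n$ always holds. The pair $(G,\mu)$ is \emph{diffusive} if also $L_\mu(n)\le C\sqrt n$ for all $n$.

The Gromov product of $x$ and $y$ at $w$ is
\[
(x|y)_w=\tfrac12\big(d(w,x)+d(w,y)-d(x,y)\big).
\]
We call $B(R)$ \emph{$\delta$-hyperbolic} if
\begin{equation}\label{eq:hyp}
(x|z)_{\id}\ge\min\{(x|y)_{\id},(y|z)_{\id}\}-\delta\qquad\text{for all }x,y,z\in B(R).
\end{equation}
Let $\delta(R)$ be the least $\delta\ge1$ for which this holds. Following Olshanskii, Osin and Sapir \cite{OOS09}, $G$ is \emph{lacunary hyperbolic} if one of its asymptotic cones is a real tree. This is equivalent to $\liminf_{R\to\infty}\delta(R)/R=0$.

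The purpose of this paper is to turn hyperbolicity at a single scale into a lower bound on the rate of escape at that scale. No assumption is made about the geometry of $G$ at other scales.

\begin{theorem}\label{main}
Suppose $G$ is not virtually cyclic, and let $\eta\in(0,1/2)$. There is $M_0=M_0(G,\mu,\eta)$ with the following property. If $B(R)$ is $\delta$-hyperbolic, where $\delta\ge1$ and $M:=R/\delta\ge M_0$, then there is an integer $n$ such that
\[
\frac{\delta^2}{M}\le n\le R\delta M^{\eta}\qquad\text{and}\qquad L^*_\mu(n)\ge M^{\frac12-\eta}\sqrt n .
\]
\end{theorem}

A lacunary hyperbolic group may be amenable without being virtually cyclic \cite{OOS09}. Erschler and Zheng \cite{EZ26} recently constructed such groups on which $L_\mu(n_i)\le C\sqrt{n_i}$ along a sequence $n_i\to\infty$, and used them to answer a question of Naor. They predicted that the subsequence is unavoidable: a diffusive group that is not virtually cyclic should never be lacunary hyperbolic \cite[end of Section 1]{EZ26}. Theorem \ref{main} settles this.

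\begin{corollary}\label{lacunary}
If $G$ is lacunary hyperbolic and not virtually cyclic, then for every $\mu$ as above,
\[
\limsup_{n\to\infty}\frac{L_\mu(n)}{\sqrt n}=\infty .
\]
\end{corollary}

The theorem also constrains groups with faster, but still sublinear, rate of escape.

\begin{corollary}\label{power}
Suppose $G$ is not virtually cyclic and $L_\mu(n)=O(n^\beta)$ for some $\beta\in[1/2,1)$. Then for every $\epsilon>0$ there is $c>0$ such that
\[
\delta(R)\ge cR^{\frac{1-\beta}{\beta}-\epsilon}\qquad\text{for all }R\ge1.
\]
If $\beta=1/2$, then $\delta(R)\ge cR$.
\end{corollary}

In Section \ref{sec:sharp} we show that the exponent $1/2$ in Theorem \ref{main} cannot be increased.

\begin{proposition}\label{sharp}
There are a group $G$ that is not virtually cyclic, a measure $\mu$, a constant $C$, and $\delta_k$-hyperbolic balls $B(R_k)$ with $M_k=R_k/\delta_k\to\infty$, such that for all $\eta>0$,
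\[
L^*_\mu(n)\le CM_k^{\frac{1+\eta}2}\sqrt n\qquad\text{whenever }\ \delta_k^2/M_k\le n\le R_k\delta_kM_k^\eta .
\]
\end{proposition}

Section \ref{sec:folner} contains a short complement. It shows that the existence of F\o lner sets in balls of linear radius, at all scales, already implies diffusivity.

\subsubsection*{Related works}

Our argument shares an ingredient with the method of Peres and Zheng \cite{PZ}. They take a test function $\phi$ supplied by the spectral profile and study the $1$-coboundary $\sigma(g)=\tau_g\phi-\phi$ along the walk. The Markov type inequality keeps $\sigma(W_n)$ small up to the time $1/\cE_\mu(\phi)$, and this confines the walk to a small set. We follow the same coboundary past that time. If the support of $\phi$ has nearly minimal size, then $\sigma(W_n)$ becomes large with very high probability, while $\sigma$ is small on a ball. As a result, the walk is self-avoiding at a coarse scale. In a hyperbolic ball, a coarsely self-avoiding path has to advance linearly.

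The use of equivariant Hilbert space embeddings for lower bounds on escape is due to Lee and Peres \cite{LP13}, building on an argument of Erschler. The estimate $\bP(|W_n|\le r)=O(r/\sqrt n)$ of Lee, Peres and Smart \cite{LPS16} cannot suffice for our purpose, since it holds on $\mathbb Z$. Bounds of order $(r/\sqrt n)^p$ for every $p$ were obtained by Peres and Zheng for groups without Shalom's property $H_{\mathrm{FD}}$, in unpublished work described in \cite{Zhe22}. Hutchcroft \cite{Hut24} obtained them for groups whose spectral profile is roughly slowly varying. He conjectured that this regularity holds for all groups of superpolynomial growth, and cited the theorem of Breuillard, Green and Tao \cite{BGT12} as evidence. Sections \ref{sec:profile} and \ref{sec:small} follow his strategy and prove, from that theorem, the regularity that we need. These two sections are auxiliary to Theorem \ref{main}.

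Random walks on non-elementary hyperbolic groups have positive speed, by Kesten's theorem \cite{Kes59}. This does not imply Corollary \ref{lacunary}. The time at which linear escape sets in depends on the hyperbolic group, and a lacunary hyperbolic group might stop resembling it before then. The content of Theorem \ref{main} is that waiting slightly longer than $\delta^2$ is enough.

Corollary \ref{lacunary} has an algebraic counterpart due to Dru\c{t}u and Sapir \cite{DS05}: if a group satisfies a law and is not virtually cyclic, then none of its asymptotic cones has a cut point. We do not prove this stronger conclusion for diffusive groups.

\section{The spectral profile}\label{sec:profile}

Let $\tau_gf(x)=f(xg)$, $P=\sum_s\mu(s)\tau_s$ and $p_*=\min_{s\in S}\mu(s)$. Norms without a subscript are $\ell^2$ norms. The Dirichlet form and the spectral profile are
\begin{gather*}
\cE_\mu(f)=\langle f,(I-P)f\rangle=\frac12\sum_{s\in S}\mu(s)\|\tau_sf-f\|^2,\\
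\Lambda_\mu(v)=\inf\big\{\cE_\mu(f):\ \|f\|=1,\ |\supp f|\le v\big\},\qquad v\ge1 .
\end{gather*}
Composing $f$ with a $1$-Lipschitz function that fixes $0$ does not increase $\cE_\mu(f)$. In particular the infimum may be taken over $f\ge0$. The function $\Lambda_\mu$ is non-increasing, and it tends to $0$ if and only if $G$ is amenable.

We begin with the one-dimensional Nash inequality, applied on a coset space.

\begin{lemma}\label{coset}
Let $\Gamma$ be a subgroup of infinite index in $G$, and let $\phi$ be finitely supported with $\|\phi\|=1$. Then for every $y\in G$,
\[
\sum_{x\in\Gamma y}\phi(x)^2\le\big(8\cE_\mu(\phi)/p_*\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
For a right coset $c$ of $\Gamma$, let $\Phi(c)=(\sum_{x\in c}\phi(x)^2)^{1/2}$. By the reverse triangle inequality,
\[
\sum_{s\in S}\sum_c\big(\Phi(cs)-\Phi(c)\big)^2\le\sum_{s\in S}\|\tau_s\phi-\phi\|^2\le2\cE_\mu(\phi)/p_* .
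\]
The Schreier graph is infinite and connected, so it contains a simple path $c_0=\Gamma y,c_1,\dots,c_m$ with $\Phi(c_m)=0$. Now
\[
\Phi(c_0)^2=\sum_{i<m}\big(\Phi(c_i)-\Phi(c_{i+1})\big)\big(\Phi(c_i)+\Phi(c_{i+1})\big).
\]
Since $\sum_c\Phi(c)^2=1$, the Cauchy--Schwarz inequality bounds this by $2(2\cE_\mu(\phi)/p_*)^{1/2}$.
\end{proof}

Taking $\Gamma$ trivial shows that $\Lambda_\mu(v)>0$ for every $v$.

A \emph{$K$-approximate group} is a finite symmetric set $H\ni\id$ such that $HH$ is covered by $K$ left translates of $H$. We use the following two theorems.
\begin{itemize}
\item The non-commutative Balog--Szemer\'edi--Gowers theorem \cite[Theorem 5.4]{Tao08}. Suppose $U\subset G$ is finite and at least $|U|^3/K$ quadruples in $U^4$ satisfy $yx^{-1}=y'x'^{-1}$. Then $|U\cap zH|\ge|U|/K'$ for some $z\in G$ and some $K'$-approximate group $H$, where $K'$ depends only on $K$.
\item The structure theorem for approximate groups \cite[Theorem 1.6]{BGT12}. A $K'$-approximate group is covered by $O_{K'}(1)$ left cosets of a finite-by-nilpotent subgroup.
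\end{itemize}
A finite-by-nilpotent group is virtually nilpotent, and a left coset of a subgroup is a right coset of a conjugate subgroup. So a set $U$ as in the first item has at least $c(K)|U|$ elements in one right coset of a virtually nilpotent subgroup, where $c(K)>0$.

\begin{proposition}\label{regular}
Suppose $G$ is not virtually nilpotent. For each $K\ge1$ there is $\lambda_K>0$ such that for all $v\ge1$,
\[
\Lambda_\mu(Kv)\ge\min\{\lambda_K,\ \Lambda_\mu(v)/32\}.
\]
\end{proposition}

\begin{proof}
Assume $\Lambda_\mu(v)>32\Lambda_\mu(Kv)$. We must bound $\Lambda_\mu(Kv)$ from below, independently of $v$. Choose $\phi\ge0$ with $\|\phi\|=1$, $|\supp\phi|\le Kv$ and $\lambda:=\cE_\mu(\phi)\le2\Lambda_\mu(Kv)$. Then $\Lambda_\mu(v)\ge16\lambda$.

We first flatten $\phi$. Let $a=(16Kv)^{-1/2}$ and $t=v^{-1/2}$, and write
\[
\phi=\min(\phi,a)+\phi_0+(\phi-t)_+,\qquad\phi_0=(\min(\phi,t)-a)_+ .
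\]
The first summand has norm at most $1/4$. The last is supported on at most $v$ points, so its squared norm is at most $\lambda/\Lambda_\mu(v)\le1/16$. Hence $\|\phi_0\|\ge1/2$. The function $f=\phi_0/\|\phi_0\|$ and its support $U=\{\phi>a\}$ therefore satisfy
\[
\cE_\mu(f)\le4\lambda,\qquad\|f\|_\infty\le2v^{-1/2},\qquad v/4\le|U|\le Kv .
\]

Next we multiply $f$ by its left translates. Set $f_g(x)=f(x)f(gx)$, a function with support $U\cap g^{-1}U$. For every $s\in G$,
\[
\sum_g\langle\tau_sf_g,f_g\rangle=\sum_xf(xs)f(x)\sum_gf(gxs)f(gx)=\langle\tau_sf,f\rangle^2 .
\]
Thus $\sum_g\|f_g\|^2=1$, and since $1-u^2\le2(1-u)$,
\[
\sum_g\cE_\mu(f_g)=\sum_s\mu(s)\big(1-\langle\tau_sf,f\rangle^2\big)\le2\cE_\mu(f)\le8\lambda .
\]
Let $T=\{g:|U\cap g^{-1}U|>v\}$. For $g\notin T$ we have $\cE_\mu(f_g)\ge16\lambda\|f_g\|^2$. It follows that
\[
\frac12\le\sum_{g\in T}\|f_g\|^2\le\frac{16}{v^2}\sum_{g\in T}|U\cap g^{-1}U|,
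\]
and so
\[
\sum_g|U\cap g^{-1}U|^2\ge\frac{v^3}{32}\ge\frac{|U|^3}{32K^3}.
\]
The left side counts the quadruples in $U^4$ with $yx^{-1}=y'x'^{-1}$. Hence there are a virtually nilpotent subgroup $\Gamma$ and $y\in G$ with $|U\cap\Gamma y|\ge c|U|$, where $c>0$ depends only on $K$. By our hypothesis on $G$, the index of $\Gamma$ is infinite. Lemma \ref{coset} gives
\[
(8\lambda/p_*)^{1/2}\ge\sum_{x\in\Gamma y}\phi(x)^2\ge a^2c|U|\ge\frac{c}{64K}.
\]
As $\Lambda_\mu(Kv)\ge\lambda/2$, this is the required lower bound.
\end{proof}

\section{Upper bounds on small ball probabilities}\label{sec:small}

In this section $\mu$ is \emph{lazy}, meaning $\mu(\id)\ge1/2$. Then $0\le P\le I$ on $\ell^2(G)$, and $\Lambda_\mu\le1/2$. The next lemma is the usual passage from a Faber--Krahn inequality to decay of the semigroup, as in \cite{Cou96}.

\begin{lemma}\label{nash}
Let $\phi\ge0$ satisfy $\|\phi\|=1$ and $|\supp\phi|\le v$. Then for all $w\ge1$ and $n\ge0$,
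\[
\|P^n\phi\|^2\le\frac{2v}w+e^{-n\Lambda_\mu(w)}.
\]
\end{lemma}

\begin{proof}
Let $f=P^n\phi$ and $b=\sqrt v/w$. Since $\|f\|_1=\|\phi\|_1\le\sqrt v$, the function $(f-b)_+$ is supported on at most $w$ points. From $f^2\le(f-b)_+^2+2bf$ we get
\[
\|f\|^2\le\frac{\cE_\mu(f)}{\Lambda_\mu(w)}+\frac{2v}w .
\]
Laziness gives $\|Pf\|^2\le\langle f,Pf\rangle=\|f\|^2-\cE_\mu(f)$. Therefore $u_n=\|P^n\phi\|^2-2v/w$ satisfies $u_{n+1}\le(1-\Lambda_\mu(w))u_n$, and $u_0\le1$.
\end{proof}

\begin{proposition}\label{small}
Suppose $G$ is amenable and not virtually nilpotent, and $\mu$ is lazy. For every $p\ge1$ there is $C_p$ such that
\[
\bP(|W_n|\le r)\le C_p\left(\frac r{\sqrt n}\right)^p\qquad\text{for all }n,r\ge1.
\]
\end{proposition}

\begin{proof}
Let $K=32^{2p}$ and $\lambda=p_*/(2r^2)$. After increasing $C_p$, we may assume that $r$ is so large that $\lambda<\min\{\lambda_K,\Lambda_\mu(1)\}$, and that $x:=n\lambda\ge1$.

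By amenability there is a least integer $v$ with $\Lambda_\mu(v)<\lambda$, and $v\ge2$. Starting from $\Lambda_\mu(v-1)\ge\lambda$, Proposition \ref{regular} gives by induction
\begin{equation}\label{eq:iterate}
\Lambda_\mu\big(K^j(v-1)\big)\ge32^{-j}\lambda\qquad\text{for all }j\ge0 .
\end{equation}

Take $\phi\ge0$ with $\|\phi\|=1$, $|\supp\phi|\le v$ and $\cE_\mu(\phi)<\lambda$. Its coboundary $\sigma(g)=\tau_g\phi-\phi$ satisfies $\|\sigma(gh)\|\le\|\sigma(g)\|+\|\sigma(h)\|$, and $\|\sigma(s)\|^2\le2\lambda/p_*=r^{-2}$ for $s\in S$. Hence $\|\sigma(g)\|\le1$ on $B(r)$. The quantity
\[
\langle\tau_g\phi,\phi\rangle=1-\tfrac12\|\sigma(g)\|^2
\]
is thus at least $1/2$ on $B(r)$. It is non-negative on all of $G$ because $\phi\ge0$. Consequently,
\[
\bP(|W_n|\le r)\le2\,\bE\langle\tau_{W_n}\phi,\phi\rangle=2\langle P^n\phi,\phi\rangle\le2\|P^n\phi\| .
\]
Choose $j\ge0$ with $32^j\le\sqrt x<32^{j+1}$. Apply Lemma \ref{nash} with $w=K^j(v-1)\ge K^jv/2$. By \eqref{eq:iterate},
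\[
\|P^n\phi\|^2\le4K^{-j}+e^{-32^{-j}x}\le4Kx^{-p}+e^{-\sqrt x}=O(x^{-p}).
\]
Since $x=p_*n/(2r^2)$, the claim follows.
\end{proof}

\section{Lower bounds on rate of escape}\label{sec:escape}

In this section we prove Theorem \ref{main} and Corollaries \ref{lacunary} and \ref{power}.

Suppose $B(R)$ is $\delta$-hyperbolic. By left invariance, \eqref{eq:hyp} holds at any base point $w$, for points within distance $R$ of $w$. Repeated bisection then gives the standard chain inequality
\begin{equation}\label{eq:chain}
(y_0|y_N)_w\ge\min_{0\le i<N}(y_i|y_{i+1})_w-\delta\lceil\log_2N\rceil
\end{equation}
for any $y_0,\dots,y_N$ within distance $R$ of $w$. We deduce that a coarsely self-avoiding path cannot stay long in a hyperbolic ball.

\begin{lemma}\label{avoid}
Let $B(R)$ be $\delta$-hyperbolic, and let $y_0=\id,y_1,\dots,y_N\in B(R/2)$ with $N\ge1$. Suppose that $D\ge0$, $\rho\ge12$ and an integer $k\ge1$ satisfy:
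\begin{enumerate}
\item[(i)] $d(y_i,y_{i+1})\le D$ for all $i<N$;
\item[(ii)] $d(y_i,y_j)>\rho$ whenever $|i-j|\ge k$;
\item[(iii)] $D+\delta\lceil\log_2N\rceil\le\rho/3$.
\end{enumerate}
Then $N<k(1+2R/\rho)$.
\end{lemma}

\begin{proof}
Fix a geodesic from $\id$ to $y_N$, and let $z$ be one of its vertices. Then $z\in B(R/2)$ and $(y_0|y_N)_z=0$. By \eqref{eq:chain} there is an index $i$ with $(y_i|y_{i+1})_z\le\delta\lceil\log_2N\rceil$. The triangle inequality gives $(y_i|y_{i+1})_z\ge d(z,y_i)-D$. So $d(z,y_i)\le\rho/3$ by (iii).

Since $\lfloor\rho/3\rfloor\ge\rho/4$, we can choose vertices $z_0=\id,z_1,\dots,z_q=y_N$ on the geodesic, with consecutive distances at most $\rho/3$ and $1\le q\le1+2R/\rho$. For each $m$ pick $i_m$ with $d(z_m,y_{i_m})\le\rho/3$, taking $i_0=0$ and $i_q=N$. Then $d(y_{i_m},y_{i_{m+1}})\le\rho$, so $|i_{m+1}-i_m|<k$ by (ii). Summing over $m$ gives $N<kq$.
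\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Each estimate below that requires $M$ to be large does so only in terms of $G$, $\mu$ and $\eta$.

Suppose first that $G$ is non-amenable. Kesten's theorem \cite{Kes59} gives $L_\mu(n)\ge cn$ for large $n$. The time $n=\lfloor R\delta M^\eta\rfloor$ is at least $M$ and at least $\delta^2/M$, so it has the required properties.

Suppose next that $G$ is virtually nilpotent. Then the ratios $R/\delta(R)$ are bounded, and the statement is vacuous for large $M_0$. Indeed, if $R_i/\delta(R_i)\to\infty$, then an asymptotic cone with scaling factors $\sqrt{R_i\delta(R_i)}$ is a real tree. By Pansu \cite{Pan83}, this cone is homeomorphic to $\mathbb R^d$, where $d\ge2$ because $G$ is not virtually cyclic. This is a contradiction.

From now on $G$ is amenable and not virtually nilpotent. Replacing $\mu$ by the law of the lazy walk does not change the word metric and does not increase $L_\mu^*$. So we may assume that $\mu$ is lazy.

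We sample the walk at multiples of the time $T=\lceil\delta^2/M\rceil$. For $M\ge2$ we have $T\le\delta^2$. If $L^*_\mu(T)\ge\sqrt{MT}$, then $n=T$ proves the theorem. Otherwise
\begin{equation}\label{eq:slow}
L^*_\mu(T)\le\sqrt2\,\delta .
\end{equation}
Indeed, either $T=1$ and $L^*_\mu(T)\le1$, or $T\le2\delta^2/M$.

Put $\epsilon=\eta/4$ and
\[
\rho=\delta M^\epsilon,\qquad k=\left\lceil\frac{\rho^2M^{2\epsilon}}{T}\right\rceil,\qquad N=\left\lceil\frac{3kR}{\rho}\right\rceil,\qquad n=NT .
\]
Note that $kT\le2\rho^2M^{2\epsilon}$ and $R/\rho\ge1$. For large $M$ it follows that
\begin{equation}\label{eq:sizes}
\frac{\delta^2}M\le n\le8R\delta M^{3\epsilon}\le R\delta M^\eta,\qquad N\le8M^{2+3\epsilon}\le M^3 .
\end{equation}
Let $y_i=W_{iT}$ for $0\le i\le N$. We check the three conditions of Lemma \ref{avoid}.

For (i), let $a=\lceil3\delta\rceil$. By \eqref{eq:slow} and Markov's inequality, the walk reaches distance $a$ within $T$ steps with probability at most $1/2$. Restart the walk each time it has moved distance $a$ from the previous restarting point. The strong Markov property gives $\bP(|W_T|\ge ma)\le2^{-m}$ for every integer $m\ge1$. With $m=\lceil4\log_2M\rceil$ and $D=ma$, condition (i) fails with probability at most $NM^{-4}\le1/M$.

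For (ii), let $j-i\ge k$. Then $y_i^{-1}y_j$ has the law of $W_{(j-i)T}$, and $(j-i)T\ge\rho^2M^{2\epsilon}$. Proposition \ref{small} with $p=7/\epsilon$ gives
\[
\bP\big(d(y_i,y_j)\le\rho\big)\le C_pM^{-7}.
\]
There are at most $N^2\le M^6$ such pairs, so (ii) fails with probability at most $C_p/M$.

Finally, $D+\delta\lceil\log_2N\rceil=O(\delta\log M)$. Hence (iii) and $\rho\ge12$ hold for large $M$.

All three conditions therefore hold with probability at least $1/2$. Since $N\ge k(1+2R/\rho)$, Lemma \ref{avoid} shows that on this event some $y_i$ lies outside $B(R/2)$. Thus $L^*_\mu(n)\ge R/4$. By \eqref{eq:sizes},
\[
\frac{L^*_\mu(n)}{\sqrt n}\ge\frac{R}{4\sqrt{8R\delta M^{3\epsilon}}}=\frac{M^{\frac12-\frac{3\eta}8}}{4\sqrt8}\ge M^{\frac12-\eta}
\]
for large $M$.
\end{proof}

To pass from $L^*_\mu$ to $L_\mu$, we use the classical argument of Ottaviani.

\begin{lemma}\label{ottaviani}
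For all $n$, we have $L^*_\mu(n)\le4\max_{j\le n}L_\mu(j)$.
\end{lemma}

\begin{proof}
Let $A=\max_{j\le n}L_\mu(j)$. Then $\bP(|W_j|\le2A)\ge1/2$ for all $j\le n$. Stopping the walk when its length first reaches $u$, we obtain
\[
\bP\Big(\max_{j\le n}|W_j|\ge u\Big)\le2\,\bP(|W_n|\ge u-2A).
\]
Integration over $u>2A$ gives $L^*_\mu(n)\le2A+2L_\mu(n)\le4A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{power}]
By Lemma \ref{ottaviani}, $L^*_\mu(n)\le Cn^\beta$ for all $n$. Fix $\eta\in(0,1/4)$ and let $M=R/\delta(R)$. If $M<M_0$, then $\delta(R)\ge R/M_0$. Otherwise Theorem \ref{main} provides $n\le R^2M^{\eta-1}$ with $M^{1/2-\eta}\le Cn^{\beta-1/2}$. Rearranging,
\[
M^{\beta-\eta(\beta+\frac12)}\le CR^{2\beta-1}.
\]
For $\beta=1/2$ this bounds $M$ by a constant. In general, taking $\eta$ small gives $M=O(R^{(2\beta-1)/\beta+\epsilon})$, which is the stated bound on $\delta(R)=R/M$.
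\end{proof}

\begin{proof}[Proof of Corollary \ref{lacunary}]
Suppose the asymptotic cone along scales $r_i$ and an ultrafilter $\omega$ is a real tree. Choose triples in $B(r_i)$ with the largest defect in \eqref{eq:hyp}. Their limit in the cone has no defect, so $\lim_\omega\delta(r_i)/r_i=0$. The case $\beta=1/2$ of Corollary \ref{power} now shows that $L_\mu(n)/\sqrt n$ is unbounded.
\end{proof}

\section{Sharpness of the escape bound}\label{sec:sharp}

We use the groups of Erschler and Zheng \cite[Section 3]{EZ26}, which are modelled on those of \cite{OOS09}. Fix a prime $p$. All groups below are generated by two elements $b,t$, and $\mu$ is the simple random walk for these generators. Write $b_i=t^ibt^{-i}$. The construction in \cite{EZ26} provides groups $\Gamma_k$, $G_k$ and $G$ with the following properties.

\begin{enumerate}
\item[(a)] The group $\Gamma_k$ maps onto the lamplighter group over $\mathbb Z$ with lamps $\mathbb Z/p\mathbb Z$, sending $b$ to the lamp generator and $t$ to the shift. The kernel $N_k$ is finite, and its elements have length at most $J_k$.
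\item[(b)] The subgroup $A_k=\langle b_0,\dots,b_{\ell_k}\rangle$ of $\Gamma_k$ is finite. The group $G_k$ is the HNN extension of $A_k$ whose stable letter $t$ conjugates $b_i$ to $b_{i+1}$ for $0\le i<\ell_k$. In particular, $G_k\to\Gamma_k$ is injective on $A_k$.
\item[(c)] The group $G$ is a quotient of every $G_k$ and maps onto the lamplighter group. The parameters can be chosen so that $\ell_k\to\infty$, $\ell_k>J_k^2$, and $G_k\to G$ is isometric on the ball of radius $R_k$, where $R_k/\ell_k\to\infty$.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{sharp}]
Take $k$ large, so that $2J_k\le\ell_k$, and drop the index from $A_k,N_k,J_k,\ell_k$. Constants $C$ depend only on $p$, and lengths are measured in $G_k$ unless stated otherwise.

We claim that
\begin{equation}\label{eq:length}
|w|\le C(m+1)+3J\qquad\text{for }w\in\langle b_0,\dots,b_m\rangle,\quad0\le m\le\ell .
\end{equation}
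Write $w=b_0^{a_0}\cdots b_m^{a_m}u$ with $0\le a_i<p$ and $u\in A\cap N$. The product of the powers $b_i^{a_i}$ has length at most $C(m+1)$. In $\Gamma_k$, the element $t^{-J}ut^J$ belongs to $N$. So it is represented by a word $x$ of length at most $J$ whose exponent sum in $t$ is zero. The word $t^Jxt^{-J}$ is a product of elements $b_i^{\pm1}$ with $0\le i\le2J$. In $G_k$ it therefore represents an element of $A$, and by (b) that element is $u$. Hence $|u|\le3J$, which proves \eqref{eq:length}.

By \eqref{eq:length}, the cosets $gA$ have diameter at most $C\ell$. They are the vertices of the Bass--Serre tree, and each edge of the Cayley graph stays in one coset or joins adjacent cosets. A geodesic from $x$ to $y$ meets every coset on the tree segment from $xA$ to $yA$. Whenever it leaves that segment, it returns through the same coset, so each of its points is within $C\ell$ of a coset on the segment. Geodesic triangles are thus $2C\ell$-slim. By \cite[Chapter III.H.1]{BH99} and (c), the ball $B(R_k)$ in $G$ is $\delta_k$-hyperbolic for $\delta_k=C'\ell$, and $M_k=R_k/\delta_k\to\infty$.

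Now run the walk on $G_k$. Its exponent sum $\theta_j$ in $t$ is a martingale with increments bounded by $1$. Cut the trajectory each time $\theta$ has moved by $\lfloor\ell/2\rfloor$ since the last cut. The expected number of cuts by time $n$ is at most $n/\lfloor\ell/2\rfloor^2$. Consider a stretch of the trajectory on which $\theta$ stays within $m\le\lfloor\ell/2\rfloor$ of its initial value. Its increment has the form $t^{-m}wt^{m+h}$ with $w\in\langle b_0,\dots,b_{2m}\rangle$ and $|h|\le m$. By \eqref{eq:length}, it has length at most $C(m+1)+3J$. Each completed stretch therefore contributes at most $C\ell$, and the unfinished one at most $C(1+\max_{j\le n}|\theta_j|)+3J$. Doob's inequality now yields
\[
L^*_\mu(n)\le C\left(\frac n\ell+\sqrt n+J\right).
\]
The same bound holds in the quotient $G$. If $\delta_k^2/M_k\le n\le R_k\delta_kM_k^\eta$, then $J/\sqrt n\le M_k^{1/2}$ and $\sqrt n/\ell\le C'M_k^{(1+\eta)/2}$. The proposition follows.
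\end{proof}

\section{Groups with F\o lner sets of linear radius}\label{sec:folner}

Among the smallness conditions compared in \cite[Section 2.2]{EZ26} are the existence of F\o lner sets in balls of linear radius, a condition studied in \cite{CTV07}, and the existence of controlled F\o lner pairs. The second is listed there as a priori stronger. When both are required at all scales, the first implies the second. This gives a convenient source of groups to which the case $\beta=1/2$ of Corollary \ref{power} applies.

\begin{proposition}
Suppose that for some $C\ge1$ and every $\epsilon\in(0,1]$ there is a nonempty set $F_\epsilon\subset B(C/\epsilon)$ with $|F_\epsilon s\triangle F_\epsilon|\le\epsilon|F_\epsilon|$ for all $s\in S$. Then there is $C'$ such that for every $r\ge1$ there are nonempty sets $F'\subset F''\subset B(C'r)$ with
\[
|F''|\le4|F'|,\qquad d(F',G\setminus F'')\ge r .
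\]
Moreover, $(G,\mu)$ is diffusive.
\end{proposition}

\begin{proof}
Let $F=F_{1/(80Cr)}$. Let $Z,Z'$ be independent and uniform on $F_{1/(2r)}$, and define
\[
u(y)=\bP(yZ^{-1}Z'\in F).
\]
For $s\in S$, the laws of $sZ^{-1}$ and $Z^{-1}$ are within $1/(4r)$ in total variation. Hence $u$ is $1/(4r)$-Lipschitz. Also $\|u\|_1=|F|$. Since $|Z^{-1}Z'|\le4Cr$ and $|Fg\triangle F|\le|g||F|/(80Cr)$ for all $g$, we have
\[
\|u-\mathbf 1_F\|_1\le|F|/20 .
\]
Set $F'=\{u\ge2/3\}$ and $F''=\{u>1/3\}$. Then $|F'|\ge\frac{17}{20}|F|$ and $|F''|\le3|F|$. The Lipschitz bound gives $d(F',G\setminus F'')\ge r$, and $F''\subset B(C'r)$ with $C'=80C^2+4C$.

The function $\phi=(u-1/3)_+$ is supported in $B(C'r)$. It satisfies $\|\phi\|^2\ge|F'|/9$ and $\cE_\mu(\phi)\le|F''|/(16r^2)$. So the lowest Dirichlet eigenvalue of $B(r)$ is $O(r^{-2})$. By \cite[Theorem 1.6]{PZ}, this bound implies $L^*_\mu(n)=O(\sqrt n)$.
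\end{proof}

\end{document}
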